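\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Spc}{\mathrm{Spc}_*}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\begin{document}

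\title[On the Motivic Bousfield--Kuhn Functor]{On the Bousfield--Kuhn Functor\\ in Motivic Homotopy Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the localization of a motivic spectrum at Morava $K$-theory is a functor of its underlying motivic space.
This holds at every prime and every positive height, over any quasicompact quasiseparated base scheme.
The proof rests on a construction of $v_n$-self-maps of finite motivic spectra over the integers.
As applications, we split the $K(n)$-localization of any motivic spectrum off that of its zeroth space, and we prove that over a perfect field $BSL$ has only one infinite $\PP^1$-loop structure up to $p$-completion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $W$ be a finite pointed complex with a self-map $v:\Sigma^e W\to W$, $e>0$.
For any pointed space $X$, precomposition with $v$ gives a sequence
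$$
\mathrm{map}(W,X)\lra\Omega^e\mathrm{map}(W,X)\lra\Omega^{2e}\mathrm{map}(W,X)\lra\cdots
$$
whose colimit is the zeroth space of a periodic spectrum.
When $X=\Omega^\infty E$, this spectrum is $(DW\wedge E)[1/v]$.
Thus some of the stable information in $E$ can be read off from the space $\Omega^\infty E$, without knowing any of its deloopings.

Bousfield \cite{Bo87} at height one, and Kuhn \cite{Ku} in general, used this observation to construct a functor $\Phi$ from pointed spaces to spectra such that $\Phi\Omega^\infty$ is localization at the Morava $K$-theory $K(n)$.
The telescopic version is in \cite{Bo01}.
The construction draws on the full strength of the periodicity theorem of Hopkins and Smith \cite{HS}, and hence on the nilpotence theorem: finite complexes of type $n$ have $v_n$-self-maps, and these are unique and natural up to iteration.

The motivic stable homotopy category has Morava $K$-theories too, but the supporting theory is largely missing.
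The nilpotence theorem fails, since the Hopf map $\eta$ is not nilpotent although it vanishes in $MGL$.
Over $\CC$, Stahn \cite{St} has constructed $v_n$-self-maps at odd primes, and Krause \cite{Kr} has studied self-maps of $p$-complete cellular spectra in general.
Over $\RR$, Bhattacharya, Guillou and Li \cite{BGL} have constructed a $v_1$-self-map, and they point out how little is known about the existence of periodic self-maps even over this field.
The problem of motivic periodicity is discussed in \cite[Section 8]{IO}, and \cite{Mo} is a recent survey.
We know of no construction of a motivic Bousfield--Kuhn functor in the literature, over any base or at any height.

In this paper we construct one over every base and at every height.
Let $S$ be a quasicompact quasiseparated scheme, $p$ a prime and $n\geq 1$.
We produce a functor $\Phi$ from pointed motivic spaces over $S$ to motivic spectra over $S$, together with a natural equivalence
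$$
\Phi(\Omega^\infty E)\simeq L_{K(n)}E
$$
for all motivic spectra $E$ (Theorem \ref{main}).
No cellularity, connectivity or finiteness condition is placed on $E$, and $p$ need not be invertible on $S$.
The same result holds with $K(n)$ replaced by any $MGL$-module of height $n$, such as mod $p$ algebraic $K$-theory for $n=1$, or by a suitable telescope.

There are two steps.
The first is to show that, for all $p$ and $n$, there is a finite motivic spectrum over $\spec\ZZ$ with a $v_n$-self-map (Theorem \ref{periodicity}).
The second is to show that a \emph{single} such map suffices to build $\Phi$, so that no nilpotence theorem or thick subcategory theorem is needed.

One input deserves mention here.
When $p$ is not invertible on $S$, we use the Hopkins--Morel isomorphism over $\ZZ$, proved in a recent preprint of Bachmann and Hopkins \cite{BHop}.
When $p$ is invertible, one may replace $\ZZ$ by $\ZZ[1/p]$ throughout, and then the published results of Hoyois \cite{Ho} and Spitzweck \cite{Sp} are enough.

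\subsection{Organization of the paper}
Section 2 fixes notation and states the facts about algebraic cobordism and motivic cohomology on which we rely.

Section 3 constructs the self-maps.
The general plan, which is to establish a vanishing line and then kill finitely many differentials by taking $p$th powers, is that of Hopkins and Smith \cite{HS}.
The use of idempotents in the group ring of a symmetric group is due to J. Smith \cite[Appendix C]{Ra}, and the use of Steinberg modules to obtain freeness goes back to Mitchell \cite{Mi}.
We depart from \cite{HS} by arguing inductively on the height in a category of filtered objects, modelled on \cite{GIKR} and \cite{Ps}.
This lets us do without any calculation in the motivic Steenrod algebra of $\ZZ$.

Section 4 constructs $\Phi$.
Inverting a self-map of $V$, as Bousfield and Kuhn do, recovers the localization of $V\wedge DV\wedge E$ from $\Omega^\infty E$.
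We show that the entire descent tower for the ring $V\wedge DV$ can be recovered by iterating this one functor.

Section 5 contains the applications.
The first is a natural splitting of $\Sigma^\infty\Omega^\infty E\to E$ after localization.
The second is a motivic version of the theorem of Adams and Priddy \cite{AP} on deloopings of $BSU$; that such results follow from the existence of $\Phi$ is an idea of Bousfield \cite{Bo87}.
The uniqueness theorems for the $K$-theory spectrum in \cite{PPR} and \cite{Ri} take all of its spaces and its structure maps as given, whereas we are given only a zeroth space.

\section{Motivic Spectra and Algebraic Cobordism}

\subsection{Motivic spaces and spectra}
All schemes are quasicompact and quasiseparated.
We write $\Spc(S)$ and $\SH(S)$ for the $\infty$-categories of pointed motivic spaces and motivic spectra, $\SS$ for the sphere spectrum, $\Hom$ for internal mapping objects and $D$ for duals.
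We set $T=(\PP^1,\infty)$, so that $T^k=S^{2k,k}$, and we call $T^k\wedge E$ a \emph{Tate twist} of $E$.
The symbol $\Omega$ means $\Hom(T,-)$, while $\Sigma^u$ means simplicial suspension.
A spectrum is \emph{cellular} if it lies in the localizing subcategory generated by the spheres $S^{a,b}$, and \emph{finite} if it lies in the thick subcategory they generate.

We need two formal consequences of the fact that $\SH(S)$ is obtained by inverting $T$ (see \cite{Ro}).
First, compact spectra, and maps between them, come from compact pointed motivic spaces after smashing with a sufficiently high power of $T$.
Second, the counits induce a natural equivalence
$$
\colim_l\ T^{-l}\wedge\Sigma^\infty\Omega^\infty(T^l\wedge E)\simeq E,
$$
which we call the \emph{standard presentation} of $E$.

Bousfield localization at a motivic spectrum $K$ is written $L_K$.
It commutes with smashing with a dualizable spectrum.

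\subsection{Modules of height $n$}
Fix a prime $p$.
Let $(L,LB)$ be the Hopf algebroid of formal group laws and strict isomorphisms, graded by \emph{weight}, which is half the topological degree.
It maps to $(\pi_{2*,*}MGL,\pi_{2*,*}(MGL\wedge MGL))$, and $MGL\wedge MGL$ is the free $MGL$-module on the monomials in $LB=L[b_1,b_2,\ldots]$; see \cite{NSO}.

Set $x_0=v_0=p$.
As in \cite{Ho}, choose polynomial generators $x_1,x_2,\ldots$ of $L$, with $x_i$ of weight $i$, such that the mod $p$ Hurewicz map $L\to\FF_p[b_1,b_2,\ldots]$ kills each $v_k:=x_{p^k-1}$.
It sends the remaining $x_i$ to a regular sequence.
Its kernel $(v_0,v_1,\ldots)$ is an invariant ideal, so for reasons of weight
$$
\eta_R(v_n)\equiv\eta_L(v_n)\pmod{v_0,\ldots,v_{n-1}}.
$$

\begin{defn}
Let $n\geq 1$. An $MGL$-module $K$ has \emph{height $n$} if $v_n$ acts invertibly on $K$ and $K[1/v_i]=0$ for $0\leq i<n$.
\end{defn}

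The main example is the Morava $K$-theory
$$
K(n)=MGL/(x_i:i\geq 0,\ i\neq p^n-1)[1/v_n].
$$
The mod $p$ algebraic $K$-theory spectrum $KGL/p$ has height one.

\subsection{Motivic cohomology over the integers}
Let $H=H\ZZ/p$ be Spitzweck's mod $p$ motivic cohomology spectrum \cite{Sp}, an $E_\infty$ ring in $\SH(\ZZ)$.

\begin{thm}[Hopkins--Morel isomorphism \cite{Ho}, \cite{Sp}, \cite{BHop}]\label{HM}
The orientation of $H$ induces an equivalence $MGL/(x_0,x_1,x_2,\ldots)\simeq H$ in $\SH(\ZZ)$.
\end{thm}

\begin{prop}\label{inputs}
The following statements hold in $\SH(\ZZ)$.
\begin{enumerate}
\item If $X$ is built by colimits and extensions from spheres $S^{a,b}$ with $a\geq b$, then $\pi_{a,b}(H\wedge X)=0$ for $a-b<-1$.
\item If $X$ is bounded below in the homotopy $t$-structure, and $p$ and $\eta$ act nilpotently on $X$, then $X\simeq\Tot(H^{\wedge\bullet+1}\wedge X)$.
\end{enumerate}
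\end{prop}

\begin{proof}
Part (1) reduces to the case $X=\SS$.
There it says that $H^{i,j}(\spec\ZZ;\ZZ/p)$ vanishes for $i>j+1$.
This holds because the weight $j$ motivic complex is zero for $j<0$ and has no Zariski cohomology sheaves above degree $j$ \cite{Ge}, \cite{Sp}.

By \cite[Theorems 2.1 and 2.2]{BO}, the nilpotent completion of a bounded below spectrum at a connective $E_\infty$ ring with the same $\underline\pi_0$ as $\SS/(p,\eta)$ is its $(p,\eta)$-completion.
Theorem \ref{HM} shows that $H$ is such a ring, exactly as in the proof of \cite[Theorem 2.3]{BO}.
This gives (2).
\end{proof}

\section{Periodic Self-Maps}

In this section the base is $\spec\ZZ$.

\subsection{A summand of a product of projective spaces}
Our first task is to find a finite complex whose cobordism comodule has very little cohomology.

\begin{prop}\label{Y}
For each $m\geq 1$ there are an integer $k$ and a retract $Y$ of $\Sigma^\infty_+(\PP^{p^m})^k_{(p)}$ with the following properties.
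\begin{enumerate}
\item $MGL\wedge Y$ is a nonzero finite sum of Tate twists of $MGL_{(p)}$, and $MGL_{*,*}(Y)$ is extended from an $(L,LB)$-comodule $C$ which is free over $L_{(p)}$.
\item If $N$ is a graded $(L,LB)$-comodule which is killed by a power of $p$ and vanishes in weights below $w_0$, then $\Ext^{s}_{LB}(L,N\otimes_L C)$ vanishes in weights below $w_0+p^ms$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal{A}=\FF_p[t_1,t_2,\ldots]$ be the quotient of $BP_*BP$ by the maximal ideal $I$ of $BP_*$, and consider its finite quotient Hopf algebra
$$
\mathcal{B}=\FF_p[t_1,\ldots,t_m]/(t_1^{p^m},t_2^{p^{m-1}},\ldots,t_m^{p}).
$$
The map $\mathcal{A}\to\mathcal{B}$ is an isomorphism in weights below $p^m$.

Put $\VV=H_*(\CC\PP^{p^m};\FF_p)$.
The group scheme $\spec\mathcal{A}$ acts on the dual $\FF_p[x]/(x^{p^m+1})$ of $\VV$ through the substitutions $x\mapsto x+\sum t_ix^{p^i}$.
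Hence $\spec\mathcal{B}$ acts faithfully, and so it is a closed subgroup of the $m$th Frobenius kernel of $G=GL(\VV)$.
Let $St$ be the Steinberg module of $G$ with highest weight
$$
\lambda=(p^m-1)(\dim\VV-1,\ldots,1,0).
$$
It is injective over that Frobenius kernel \cite[II.10.2]{Ja}, and therefore over $\spec\mathcal{B}$.
It is also the indecomposable tilting module of highest weight $\lambda$.
The partition $\lambda$ has distinct parts, so it is $p$-regular, and $St$ is therefore a summand of $\VV^{\otimes k}$ for $k=|\lambda|$ \cite[Chapter II.E]{Ja}.

The group ring $\FF_p[\Sigma_k]$ surjects onto the $G$-endomorphisms of $\VV^{\otimes k}$ \cite{dCP}, so $St$ is cut out by an idempotent of $\FF_p[\Sigma_k]$.
Since $\QQ$ is a splitting field for $\Sigma_k$, this lifts to an idempotent of $\ZZ_{(p)}[\Sigma_k]$.
Let $Y$ and $C$ be the corresponding summands of $\Sigma^\infty_+(\PP^{p^m})^k_{(p)}$ and $MU_{2*}((\CC\PP^{p^m})^k)_{(p)}$.
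Then (1) follows from the projective bundle formula.

For (2) we may work with $BP_*BP$-comodules.
The $I$-adic filtration of $N$ is finite in each weight, so we may assume that $IN=0$.
The group in question is then $\Ext^s_{\mathcal{A}}(\FF_p,N')$, where $N'=N\otimes St$ is injective over $\mathcal{B}$ and vanishes below weight $w_0$.
Write $N'\cong\mathcal{B}\otimes N_0$ as a graded $\mathcal{B}$-comodule.
The projection $N'\to N_0$ is adjoint to an $\mathcal{A}$-comodule map $N'\to\mathcal{A}\otimes N_0$, which is split injective over $\mathcal{B}$ and bijective in weights below $w_0+p^m$.
As $\mathcal{A}$ is injective over $\mathcal{B}$, the cokernel is again injective over $\mathcal{B}$, and it vanishes below weight $w_0+p^m$.
Induction on $s$ finishes the proof.
\end{proof}

\subsection{Keeping track of Adams filtration}
The class $v_n$ has Adams filtration one, and we need a category in which this is remembered when cofibers are formed.

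Periodic algebraic cobordism $PMGL\simeq\bigvee_{k\in\ZZ}T^k\wedge MGL$ is an $E_\infty$ ring \cite{GS}, \cite{BHoy}.
Hence so is $P=H\wedge PMGL$, and $T\wedge P\simeq P$ as $P$-modules.
For a cellular spectrum $X$, let $A^t(X)$ be the ordinary spectrum of maps from $\SS$ to $P^{\wedge t+1}\wedge X$, and put $A^t=A^t(\SS)$.
Checking on spheres, we see that $X\mapsto A^\bullet(X)$ is an exact symmetric monoidal functor from cellular spectra to
$$
\D=\lim_{t\in\Delta}\mathrm{Mod}(A^t).
$$
Since $P$ is an $H$-algebra which has $H$ as a retract, the $P$-based and $H$-based Adams resolutions have the same totalization and the same $E_2$-term.
In particular, for cellular $X$ as in Proposition \ref{inputs}(2),
\begin{equation}\label{complete}
\pi_{2w,w}X\cong[A^\bullet(T^w),A^\bullet(X)]_{\D}.
\end{equation}

A filtered spectrum is a sequence $\cdots\to F^{j+1}\to F^j\to\cdots$, and it is \emph{complete} if its limit is zero.
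The Whitehead filtration $F^j=\tau_{\geq j}$ is a lax symmetric monoidal functor from spectra to filtered spectra.
We may therefore form the stable symmetric monoidal $\infty$-category
$$
\F=\lim_{t\in\Delta}\mathrm{Mod}(\tau_{\geq *}A^t),
$$
where modules are taken in filtered spectra.
Passing to the colimit of the filtration defines an exact symmetric monoidal \emph{realization} functor $\F\to\D$.

Call a cellular spectrum $X$ \emph{projective} if the $H$-module $H\wedge X$ is a retract of a sum of modules $S^{a,b}\wedge H$.
Then $A^t(X)$ is a retract of a sum of shifts of $A^t$.
It follows that $\nu X=\tau_{\geq *}A^\bullet(X)$ is an object of $\F$ realizing to $A^\bullet(X)$, and that $\nu$ is symmetric monoidal on projective spectra.
Moreover $\nu$ preserves those cofiber sequences which split after smashing with $H$, and it inverts $X\to X_{(p)}$.
We write $M=\nu MGL$, which is an $E_\infty$ ring in $\F$.

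For $Z\in\F$, let $F^*_w(Z)$ be the filtered spectrum $\Tot(\nu T^{-w}\wedge Z)$, and put
$$
\pi_{u,w,j}Z=\pi_uF^j_w(Z),\qquad\bar\pi_{u,w,j}Z=\pi_u\gr^jF^*_w(Z).
$$
The functor $\pi_{u,w,j}$ is corepresented by an invertible object $\SS^{u,w,j}$, namely $\Sigma^u\nu T^w$ with its filtration shifted by $j$.
An object of $\F$ is \emph{finite} if it lies in the thick subcategory generated by these spheres.
For instance, $\nu Y$ is finite for $Y$ as in Proposition \ref{Y}.

If $X$ is projective, then $F^*_w(\nu X)$ is complete, and
\begin{equation}\label{E2}
\bar\pi_{u,w,j}(\nu X)\cong H^{j-u}\big(\pi_{j+2w,w}(H^{\wedge\bullet+1}\wedge X)\big)
\end{equation}
is the Adams $E_2$-term of $X$.
Taking $j=0$, we see that the map $\pi_{0,w,1}\nu X\to\pi_{0,w,0}\nu X$ is injective, with image the kernel of the Hurewicz map to $H_{2w,w}(X)$.
Consequently $p$ lifts uniquely to $\tilde p\in\pi_{0,0,1}\nu\SS$, and $v_k$ lifts uniquely to $\tilde v_k\in\pi_{0,p^k-1,1}M$.
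The same injectivity, for $X=MGL\wedge MGL$, shows that
\begin{equation}\label{invariant}
\eta_R(\tilde v_n)\equiv\eta_L(\tilde v_n)\pmod{\eta_L(\tilde v_0),\ldots,\eta_L(\tilde v_{n-1})}
\end{equation}
in $\pi_{0,*,*}(M\wedge M)$.

\subsection{A vanishing line}
Fix $n\geq 1$ and put $d=p^n-1$.

\begin{lem}\label{line}
The group $\pi_{u,w,j}\big(M/(\tilde v_0,\ldots,\tilde v_{n-1})\big)$ vanishes if
$$
w<dj-p^nu-1.
$$
\end{lem}

\begin{proof}
Call a degree $(u,w,j)$ \emph{low} if it satisfies this inequality.
If $i=p^k-1$, put $\epsilon_i=1$ and $\tilde x_i=\tilde v_k$; otherwise put $\epsilon_i=0$ and $\tilde x_i=\nu x_i$.
Thus $\tilde x_i\in\pi_{0,i,\epsilon_i}M$.
Let $J_0=\{p^k-1:0\leq k<n\}$, and for finite sets $J\supset J_0$ put
$$
M_J=M/(\tilde x_i:i\in J),\qquad B_J=MGL/(x_i:i\in J).
$$

We claim that, in each cosimplicial degree $t$, the $j$th graded piece of $M_J$ has homotopy only in degree $j$.
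This is true for $M$, where the homotopy of the associated graded is $(\pi_*A^t)[b_1,b_2,\ldots]$.
It remains true after killing the $\tilde x_i$ with $\epsilon_i=0$, since these act by a regular sequence.
If $\epsilon_i=1$, the $j$th graded piece of the source of multiplication by $\tilde x_i$ is concentrated in degree $j-1$, so that of the cofiber is again concentrated in degree $j$.
This proves the claim.
The $j$th filtration stage of $M_J$ is $(j-c)$-connective for some constant $c$, so $M_J$ is the Whitehead filtration of its realization $A^\bullet(B_J)$.
Hence $\bar\pi_{*,*,*}M_J$ is given by the right side of \eqref{E2} with $X=B_J$.

This has two consequences, by Theorem \ref{HM} and Proposition \ref{inputs}(1).
First, $\bar\pi_{u,w,j}M_J=0$ if $j+w<-1$.
Second, $\colim_J\bar\pi_{u,w,j}M_J$ is the Adams $E_2$-term of $H$, which vanishes unless $j=u$ and $u+w\geq-1$.
In particular the colimit vanishes in low degrees.

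Suppose that $\bar\pi_{u,w,j}M_J\neq0$ for some $J$ and some low degree, and choose these with $j+w$ minimal.
Let $J'\supset J$ and $i\notin J'$.
The kernel of
$$
\bar\pi_{u,w,j}M_{J'}\lra\bar\pi_{u,w,j}M_{J'\cup\{i\}}
$$
is a quotient of $\bar\pi_{u,w-i,j-\epsilon_i}M_{J'}$.
This degree is low because $i\geq d\epsilon_i$, and $i>0$, so the group vanishes by minimality.
Thus $\bar\pi_{u,w,j}M_J$ injects into the colimit, a contradiction.

Finally, if $(u,w,j)$ is low then so is $(u',w,j')$ for all $u'\leq u$ and $j'\geq j$.
Hence all the graded pieces of the complete filtration on $F^j_w(M_{J_0})$ are $u$-connected, and so is $F^j_w(M_{J_0})$ itself.
\end{proof}

\begin{defn}
A finite object $Z$ of $\F$ is \emph{$n$-torsion} if the $M$-module $M\wedge Z$ lies in the thick subcategory generated by the modules $\SS^{u,w,j}\wedge M/(\tilde v_0,\ldots,\tilde v_{n-1})$.
\end{defn}

This property is preserved by smashing with a finite object.
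It implies that $\tilde v_0,\ldots,\tilde v_{n-1}$ act nilpotently on $M\wedge Z$, and hence so does $p$.
By Lemma \ref{line}, it also implies that there is a constant $c$ with
\begin{equation}\label{bound}
\pi_{u,w,j}(M\wedge Z)=\bar\pi_{u,w,j}(M\wedge Z)=0\qquad\text{for }w<dj-p^nu-c.
\end{equation}

\begin{prop}\label{horizontal}
Let $Z$ be $n$-torsion, and let $Y$ be as in Proposition \ref{Y} with $m=n+1$.
Then there is an integer $s_0\geq 1$ such that
$$
H^s\big(\pi_{u,dk,k}(M^{\wedge\bullet+1}\wedge Z\wedge\nu Y)\big)=0
$$
for all $s>s_0$, all $u\leq s$ and all $k$.
\end{prop}

\begin{proof}
Write $MGL^{\wedge s+1}=\bigvee_\alpha T^{|\alpha|}\wedge MGL$, where $\alpha$ runs over the monomial basis of $LB^{\otimes_L s}$.
Consider the map
$$
F^*_w(M^{\wedge s+1}\wedge Z)\lra\prod_\alpha F^*_{w-|\alpha|}(M\wedge Z).
$$
Since $Z$ is finite, both sides are complete, and by \eqref{E2} the map on the homotopy of associated gradeds is the inclusion of the direct sum into the product.
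By \eqref{bound}, only finitely many $\alpha$ contribute in each degree, either to $\bar\pi$ or to $\pi$.
The map is therefore an equivalence, and
$$
\pi_{u,*,j}(M^{\wedge s+1}\wedge Z)\cong LB^{\otimes_L s}\otimes_L\pi_{u,*,j}(M\wedge Z).
$$

Thus $N=\pi_{u,*,k}(M\wedge Z)$ is a graded $(L,LB)$-comodule, killed by a power of $p$.
By Proposition \ref{Y}(1), the cosimplicial group in the statement is the weight $dk$ part of the cobar complex of $N\otimes_LC$.
Now $N$ vanishes below weight $dk-p^nu-c$.
By Proposition \ref{Y}(2), the cohomology group is zero as soon as $p^nu+c<p^{n+1}s$.
For $u\leq s$ this holds once $s$ is large, independently of $k$.
\end{proof}

\subsection{A power of $v_n$ is realized}
The next proposition is the inductive step.

\begin{prop}\label{step}
Let $Z$ and $Y$ be as in Proposition \ref{horizontal}, and put $U=Z\wedge\nu Y$.
For some even $N>0$ there is a map
$$
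\tilde v:\SS^{0,dN,N}\wedge U\lra U
$$
such that $M\wedge\tilde v$ is multiplication by $\tilde v_n^N$, and such that the self-map $\tilde v\wedge1-1\wedge\tilde v$ of $U\wedge U$ is nilpotent.
\end{prop}

\begin{proof}
Let $R=U\wedge DU$ be the endomorphism ring of $U$.
In each cosimplicial degree $t$, the unit of $M$ is a split monomorphism of $\tau_{\geq*}A^t$-modules.
Hence $R\simeq\Tot(M^{\wedge\bullet+1}\wedge R)$.
Mapping in the powers of $\SS^{0,d,1}$ gives a cosimplicial graded ring spectrum, and so a multiplicative spectral sequence
$$
E_2^{s,u}(k)=H^s\big(\pi_{u,dk,k}(M^{\wedge\bullet+1}\wedge R)\big)\Longrightarrow\pi_{u-s,dk,k}R.
$$
It is killed by some power $p^a$.
Proposition \ref{horizontal}, applied to $Z\wedge DU$, shows that $E_2^{s,u}(k)=0$ for $s>s_0$ and $u\leq s$.

The switch map of $T\wedge T$ becomes the identity after smashing with $MGL$.
Elements of $\pi_{0,*,*}M^{\wedge s+1}$ are therefore central in the homotopy of $M^{\wedge s+1}\wedge R$.
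By \eqref{invariant}, the difference $\eta_R(\tilde v_n)-\eta_L(\tilde v_n)$ is nilpotent in the homotopy of $M\wedge M\wedge R$, and so is $p$.
The binomial theorem now shows that $y=\tilde v_n^{p^l}$ is a cocycle for large $l$.
All the iterated cofaces of $y$ in a given cosimplicial degree agree and are central, so $y$ is central in $E_2$.

If a power $z$ of $y$ survives to $E_r$, then
$$
d_r(z^{p^a})=p^az^{p^a-1}d_r(z)=0.
$$
So some power $\tilde v_n^N$ of $y$, which we may take with $N$ even, lifts to the partial totalization $\Tot_{s_0}$.
The obstructions to lifting it to $\Tot$ lie in the groups $E_2^{s,s-1}(N)$ with $s>s_0$, and these vanish.
We obtain $\tilde v\in\pi_{0,dN,N}R$ with image $\tilde v_n^N$ in the homotopy of $M\wedge R$, as required.

The spectral sequence for $R\wedge R$ has the same kind of vanishing region.
The vanishing of $E_2^{s,s}(k)$ for large $s$ makes the tower $\pi_1\Tot_s$ Mittag-Leffler, and shows that the filtration of $\pi_{0,dk,k}(R\wedge R)$ is finite, of length bounded independently of $k$.
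The element $\tilde v\wedge1-1\wedge\tilde v$ vanishes in $M\wedge R\wedge R$, so it has positive filtration and is nilpotent.
\end{proof}

\begin{thm}\label{periodicity}
For every prime $p$ and every $n\geq1$ there are a finite spectrum $V\in\SH(\ZZ)$, positive integers $N_0,\ldots,N_n$ with $N_n$ even, and a map
$$
v:T^{(p^n-1)N_n}\wedge V\lra V
$$
with the following properties.
\begin{enumerate}
\item The $MGL$-module $MGL\wedge V$ is a nonempty finite sum of Tate twists of $MGL/(v_0^{N_0},\ldots,v_{n-1}^{N_{n-1}})$.
\item The $MGL$-module map $MGL\wedge v$ is multiplication by $v_n^{N_n}$.
\item The self-map $v\wedge1-1\wedge v$ of $V\wedge V$ is nilpotent.
\end{enumerate}
\end{thm}

\begin{proof}
We construct by induction a finite spectrum $V_n$ satisfying (1), on which $p$ and $\eta$ act nilpotently.
Along with it we construct a finite object $Z_n$ of $\F$ which realizes to $A^\bullet(V_n)$, and for which $M\wedge Z_n$ is a finite sum of modules
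$$
\nu T^k\wedge M/(\tilde v_0^{N_0},\ldots,\tilde v_{n-1}^{N_{n-1}}).
$$
In particular $Z_n$ is $n$-torsion.
Since $\Sigma^\infty\PP^2$ is a Tate twist of the cofiber of $\eta$, we may start with
$$
V_1=\Sigma^\infty\PP^2/p,\qquad Z_1=\nu(\Sigma^\infty\PP^2)/\tilde p,\qquad N_0=1.
$$

Given $V_n$ and $Z_n$, let $Y$ be as in Proposition \ref{horizontal}, and put $V=V_n\wedge Y$ and $U=Z_n\wedge\nu Y$.
As $V_n$ is $p$-local, $V$ is a retract of the smash product of $V_n$ with a product of projective spaces, so it is finite.
It satisfies (1) by Proposition \ref{Y}(1), and likewise $M\wedge U$ has the same form as $M\wedge Z_n$.

Let $\tilde v$ be the self-map of $U$ given by Proposition \ref{step}, and put $N_n=N$.
Write $R=V\wedge DV$.
The isomorphism \eqref{complete} applies to each of $R$, $MGL\wedge R$ and $R\wedge R$.
For $R$, it shows that the realization of $\tilde v$ is $A^\bullet(v)$ for a self-map $v$ of $V$.
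For the other two, it shows that $v$ satisfies (2) and (3).
The induction continues with $V_{n+1}$ and $Z_{n+1}$ the cofibers of $v$ and $\tilde v$.
\end{proof}

\section{The Bousfield--Kuhn Functor}

We return to an arbitrary base $S$.

\subsection{Inverting a self-map}
We isolate what the construction requires of a homology theory.

\begin{defn}
A motivic spectrum $K$ is \emph{admissible} if there are a dualizable spectrum $V$, an integer $e>0$ and a map $v:T^e\wedge V\to V$ such that $K\wedge v$ is an equivalence, and such that $V\wedge Z=0$ implies $K\wedge Z=0$.
\end{defn}

Fix such $K$, $V$ and $v$, and put $R=V\wedge DV$.
Dualizable spectra are compact.
So for some $r\geq0$ there are a pointed motivic space $W$ with $\Sigma^\infty W\simeq T^r\wedge DV\wedge V$, and maps of spaces
$$
w:T^e\wedge W\lra W,\qquad\varepsilon:W\lra T^r
$$
which stabilize to twists of $1\wedge v$ and of the evaluation map, respectively.

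The dual of $\varepsilon$ is a twist of the unit $\SS\to R$.
The dual of $w$ is a twist of a map $R\to T^{-e}\wedge R$.
This map is a $K$-equivalence, because the dual of a $K$-acyclic dualizable spectrum is $K$-acyclic.
Put
$$
Q=\colim\{R\lra T^{-e}\wedge R\lra T^{-2e}\wedge R\lra\cdots\},
$$
and let $\iota:\SS\to Q$ be the composite of the unit with the $K$-equivalence $R\to Q$.

For a pointed motivic space $X$, the map $w^*:\Hom(W,X)\to\Omega^e\Hom(W,X)$ has an adjoint $T^e\wedge\Hom(W,X)\to\Hom(W,X)$.
Using this for the transition maps, define
$$
\Psi(X)=\colim_m\ T^{-em}\wedge\Sigma^\infty\Hom(W,X).
$$
Let $\theta:\Omega^r\to\Omega^\infty\Psi$ be the natural transformation
$$
\Omega^rX\stackrel{\varepsilon^*}{\lra}\Hom(W,X)\lra\Omega^\infty\Sigma^\infty\Hom(W,X)\lra\Omega^\infty\Psi(X).
$$

\begin{lem}\label{telescope}
There is a natural equivalence $\Psi(\Omega^\infty E)\simeq T^{-r}\wedge Q\wedge E$, under which $\theta_{\Omega^\infty E}$ is naturally identified with $\Omega^\infty(T^{-r}\wedge\iota\wedge E)$.
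\end{lem}

\begin{proof}
Put $E_m=T^{-em}\wedge\Hom(\Sigma^\infty W,E)$.
The map $w$ makes these into a sequence with colimit $T^{-r}\wedge Q\wedge E$.
Applying the standard presentation to this sequence gives a diagram
$$
(l,m)\longmapsto T^{-el}\wedge\Sigma^\infty\Omega^\infty(T^{el}\wedge E_m),
$$
natural in $E$, with the same colimit.
Its diagonal is cofinal, and it is the sequence defining $\Psi(\Omega^\infty E)$, since $\Omega^\infty E_0=\Hom(W,\Omega^\infty E)$.

The map from the $(0,0)$ term to the colimit factors through the counit $\Sigma^\infty\Omega^\infty E_0\to E_0$.
By the triangle identity, $\theta_{\Omega^\infty E}$ is therefore obtained by applying $\Omega^\infty$ to
$$
T^{-r}\wedge E\stackrel{\varepsilon^*}{\lra}E_0\lra\colim_mE_m,
$$
which is $T^{-r}\wedge\iota\wedge E$.
\end{proof}

\subsection{A tower of functors}
It remains to remove the factor $Q$.
Define spectra $C_k$ with maps $\iota_k:\SS\to C_k$ as follows.
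Put $C_1=Q$ and $\iota_1=\iota$.
Given $\iota_k$, form the square
\begin{equation}\label{square}
\vcenter{\xymatrix{
\SS\ar[r]^-{\iota}\ar[d]_{\iota_k} & Q\ar[d]^{Q\wedge\iota_k}\\
C_k\ar[r]^-{\iota\wedge C_k} & Q\wedge C_k,}}
\end{equation}
and let $\iota_{k+1}$ be the induced map from $\SS$ to the pullback $C_{k+1}$.
If $f:I\to\SS$ is the fiber of $\iota$, then the fiber of $\iota_k$ is $I^{\wedge k}$, and the projection $C_{k+1}\to C_k$ induces $f\wedge I^{\wedge k}$ on fibers.

\begin{prop}\label{tower}
There is a tower of functors $\cdots\to\Phi_2\to\Phi_1$ from $\Spc(S)$ to $\SH(S)$, with $\Phi_1=T^r\wedge\Psi$, and an equivalence of towers
$$
\{\Phi_k(\Omega^\infty E)\}\simeq\{C_k\wedge E\}
$$
natural in $E$.
\end{prop}

\begin{proof}
We construct functors $\Psi_k$, natural transformations $\theta_k:\Omega^{rk}\to\Omega^\infty\Psi_k$, and natural equivalences
$$
\Psi_k(\Omega^\infty E)\simeq T^{-rk}\wedge C_k\wedge E
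$$
under which $\theta_k$ is naturally identified with $\Omega^\infty(T^{-rk}\wedge\iota_k\wedge E)$.
For $k=1$ we take $\Psi$ and $\theta$, and use Lemma \ref{telescope}.

Given these data for $k$, apply Lemma \ref{telescope} to the spectrum $\Psi_k(X)$, and define $\Psi_{k+1}(X)$ to be the pullback of
$$
\Psi(\Omega^{rk}X)\xrightarrow{\Psi(\theta_k)}\Psi(\Omega^\infty\Psi_kX)\simeq T^{-r}\wedge Q\wedge\Psi_kX\xleftarrow{\ \iota\ }T^{-r}\wedge\Psi_kX.
$$
Naturality of $\theta$ gives a commutative square
$$
\xymatrix{
\Omega^r\Omega^{rk}X\ar[r]^-{\theta}\ar[d]_{\Omega^r\theta_k} & \Omega^\infty\Psi(\Omega^{rk}X)\ar[d]^{\Omega^\infty\Psi(\theta_k)}\\
\Omega^r\Omega^\infty\Psi_kX\ar[r]^-{\theta} & \Omega^\infty\Psi(\Omega^\infty\Psi_kX).}
$$
Lemma \ref{telescope} identifies its bottom edge with $\Omega^\infty(T^{-r}\wedge\iota\wedge\Psi_kX)$.
Since $\Omega^\infty$ preserves pullbacks, the square defines $\theta_{k+1}$.

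Now let $X=\Omega^\infty E$.
By induction, $\theta_k$ is $\Omega^\infty$ of the map of spectra $T^{-rk}\wedge\iota_k\wedge E$.
The identification in Lemma \ref{telescope} is natural for maps of spectra.
Applied to this map, it identifies the entire square with $\Omega^\infty$ of the smash product of \eqref{square} with $T^{-r(k+1)}\wedge E$.
On the bottom edge it is the identification used to define $\theta_{k+1}$.
This gives the required descriptions of $\Psi_{k+1}(\Omega^\infty E)$ and $\theta_{k+1}$.
It also identifies the projection $\Psi_{k+1}\to T^{-r}\wedge\Psi_k$ with the map induced by $C_{k+1}\to C_k$.
We set $\Phi_k=T^{rk}\wedge\Psi_k$.
\end{proof}

\subsection{$\Phi\Omega^\infty$ is localization}
For a pointed motivic space $X$, define
$$
\Phi(X)=\lim_kL_K\Phi_k(X).
$$

\begin{prop}\label{criterion}
If $K$ is admissible, then $\Phi\circ\Omega^\infty\simeq L_K$.
\end{prop}

\begin{proof}
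By Proposition \ref{tower}, the maps $\iota_k$ induce a natural map $L_KE\to\Phi(\Omega^\infty E)$.
Its fiber is the $K$-local spectrum $Z=\lim_kL_K(I^{\wedge k}\wedge E)$.
Since $R$ is dualizable,
$$
R\wedge Z\simeq\lim_kL_K(R\wedge I^{\wedge k}\wedge E).
$$
The map $R\wedge\iota$ is the split monomorphism $R\to R\wedge R$ followed by a $K$-equivalence.
Its fiber $R\wedge f$ therefore becomes null after smashing with any spectrum and localizing.
So the transition maps in the last tower are null, and $R\wedge Z=0$.
As $V$ is a retract of $R\wedge V$, we get $V\wedge Z=0$, and then $K\wedge Z=0$.
Being both $K$-local and $K$-acyclic, $Z$ is zero.
\end{proof}

\begin{thm}\label{main}
Let $S$ be a quasicompact quasiseparated scheme, $p$ a prime and $n\geq1$.
Let $K\in\SH(S)$ be an $MGL$-module of height $n$, for example $K(n)$, or let $K$ be the telescope $V[1/v]$ of the self-map of Theorem \ref{periodicity}.
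Then there is a functor $\Phi:\Spc(S)\to\SH(S)$ with a natural equivalence
$$
\Phi\circ\Omega^\infty\simeq L_K.
$$
\end{thm}

\begin{proof}
Pull back $V$ and $v$ from Theorem \ref{periodicity} to $S$.
We check that they make $K$ admissible.

Suppose that $K$ is a module of height $n$.
By (2), $K\wedge v$ is multiplication by a power of $v_n$, so it is an equivalence.
If $V\wedge Z=0$, then (1) gives
$$
(K\wedge Z)/(v_0^{N_0},\ldots,v_{n-1}^{N_{n-1}})=0.
$$
An $MGL$-module $B$ with $B/v_i^{N_i}=0$ and $B[1/v_i]=0$ is zero.
Using this for $i=n-1,\ldots,0$ in turn, we find that $K\wedge Z=0$.

Suppose that $K=V[1/v]$.
Clearly $V\wedge Z=0$ implies $K\wedge Z=0$.
The self-maps $v\wedge1$ and $1\wedge v$ of $V\wedge V$ commute, as $N_n$ is even, and by (3) their difference is nilpotent.
Inverting the first therefore inverts the second, so $K\wedge v$ is an equivalence.
\end{proof}

\section{Applications}

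\subsection{Splitting a spectrum off its zeroth space}
The classical consequences of the Bousfield--Kuhn functor now carry over.

\begin{cor}\label{splitting}
Let $S$ and $K$ be as in Theorem \ref{main}, and let $E,E'\in\SH(S)$.
\begin{enumerate}
\item The counit $L_K\Sigma^\infty\Omega^\infty E\to L_KE$ has a natural section.
In particular, $K_{*,*}(E)$ is a natural summand of the reduced $K$-homology of $\Omega^\infty E$.
\item If $E'$ is $K$-local, the map $[E,E']\to[\Omega^\infty E,\Omega^\infty E']$ from stable to unstable operations is split injective.
\item If $\Omega^j\Omega^\infty E\simeq\Omega^j\Omega^\infty E'$ as pointed motivic spaces for some $j$, then $L_KE\simeq L_KE'$.
A map $E\to E'$ which induces such an equivalence is a $K$-equivalence.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply $\Phi$ to the unit $\Omega^\infty E\to\Omega^\infty\Sigma^\infty\Omega^\infty E$.
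Part (2) follows from (1) by mapping into $E'$.
For (3), note that $\Phi(\Omega^j\Omega^\infty E)\simeq T^{-j}\wedge L_KE$.
\end{proof}

For a $KGL$-module, localization at $KGL/p$ is just $p$-completion.
So over any base, and at any prime, the $p$-completion of a $KGL$-module is determined as a motivic spectrum by its zeroth space.

\subsection{$BSL$ has a unique $p$-adic delooping}
Let the base be a perfect field $k$, of any characteristic.
We use the $t$-structure on effective spectra of \cite{Ba}.
Its connective objects are the very effective spectra, it is detected by the weight zero homotopy sheaves $\underline\pi_{i,0}$, and these sheaves detect equivalences of effective spectra.
A map between such sheaves is zero, or an isomorphism, if it is so on all finitely generated fields over $k$.

Let $kgl$ be the effective cover of $KGL$, and put $ksl=T^2\wedge kgl$.
The slices of $KGL$ are the spectra $T^q\wedge H\ZZ$ \cite{Le}.
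Hence the cofiber of $ksl\to KGL$ has just two nonzero weight zero homotopy sheaves, $\ZZ$ in degree zero and $\GG_m$ in degree one, and $\Omega^\infty ksl\simeq BSL$.

We also need some facts about the operations $\gamma^l$, which are represented by self-maps of $BGL$ \cite{Ri}.
The exterior power $\lambda^a$ acts on $\tilde K^0(T^j)=\ZZ$ by $(-1)^{a-1}a^{j-1}$, so $\gamma^l$ acts there by
$$
g_{l,j}=\sum_{a=1}^l(-1)^{a-1}\binom{l-1}{a-1}a^{j-1}.
$$
This integer is zero for $l>j$, and
\begin{equation}\label{kummer}
g_{l,j}\equiv g_{l,j+p-1}\pmod p\qquad\text{for }j\geq2.
\end{equation}
By theorems of Kratzer \cite{Kra} and Soul\'e \cite{So}, if $F$ is a field and $i\geq2$, the $\gamma$-filtration of $K_i(F)$ is finite and begins in filtration two, and $\gamma^l$ acts on its $j$th graded piece by $g_{l,j}$.

\begin{thm}\label{AP}
Let $E$ be a very effective motivic spectrum over a perfect field, with $\Omega^\infty E\simeq BSL$ as pointed motivic spaces.
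Then $E^\wedge_p\simeq ksl^\wedge_p$ for every prime $p$.
\end{thm}

\begin{proof}
Put $K=KGL/p$ and $\hat K=KGL^\wedge_p$, and use the notation of Section 4.
The map $ksl\to KGL$ induces an equivalence on $\Omega^2\Omega^\infty$.
By Corollary \ref{splitting}(3), the canonical map $h:ksl\to\hat K$ is a $K$-localization, and there is also a $K$-localization $g:E\to\hat K$.
We regard both $\Omega^\infty g$ and $\Omega^\infty h$ as maps $BSL\to\Omega^\infty\hat K$.

Since $BSL$ is a retract of $BGL$, and $\hat K^{0,0}(BGL)=\ZZ_p[\![\gamma^1,\gamma^2,\ldots]\!]$, the map $\Omega^\infty g$ is given by a power series in the $\gamma^l$ without constant term.
Let $\sum c_l\gamma^l$ be its linear part.
Suppose that $X$ is compact and is a simplicial suspension.
Then products vanish in $\tilde K^0(X)$, and any map from $X$ to $BGL$ factors through a finite Grassmannian.
So $\Omega^\infty g$ sends $a\in[X,BSL]$ to the finite sum $\sum c_l\gamma^l(a)$.
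In particular, for $j\geq2$ it sends the generator $\beta^j$ of $[T^j,BSL]$ to $u_j\beta^j$, where $u_j=\sum_lc_lg_{l,j}$.

We claim that $u_j$ is a unit for all $j\geq2$.
By \eqref{kummer} we may assume that $j\geq r$.
For any pointed motivic space $X$, the transformation $\theta$ and the projection $\Phi\to L_K\Phi_1$ give natural maps
$$
[T^j,X]\lra\pi_{2j,j}L_K\Phi_1(X)\longleftarrow\pi_{2j,j}\Phi(X).
$$
Let $\Lambda(X)$ be the image of the second.
For $X=\Omega^\infty\hat K$, both maps are the map $\ZZ_p\to\pi_{2j,j}(R\wedge\hat K)$ induced by the unit of $R$.
The ring $R\wedge\hat K$ is nonzero and $p$ is nilpotent in it, so $\Lambda(\Omega^\infty\hat K)$ is a nonzero finite cyclic $p$-group generated by the image of $\beta^j$.
Both $\Phi$ and $L_K\Phi_1$ take $\Omega^\infty g$ and $\Omega^\infty h$ to equivalences.
Using $h$, we see that the image of $\beta^j\in[T^j,BSL]$ lies in $\Lambda(BSL)$ and generates it.
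Using $g$, we conclude that the image of $u_j\beta^j$ generates $\Lambda(\Omega^\infty\hat K)$.
This proves the claim.

Let $F$ be a finitely generated field over $k$.
The claim and the $\gamma$-filtration show that $\sum c_l\gamma^l$ acts bijectively on $K_i(F)/p$ and on the $p$-torsion subgroup $K_i(F)[p]$, for all $i\geq2$.
For $i\geq3$, mapping a Moore space into $BSL$ identifies $\underline\pi_{i,0}(E/p)(F)$ with $K_i(F;\ZZ/p)$, and identifies the map induced by $g$ with $\sum c_l\gamma^l$.
This operator preserves the exact sequence
$$
0\lra K_i(F)/p\lra K_i(F;\ZZ/p)\lra K_{i-1}(F)[p]\lra0,
$$
so it is bijective.
For $i=2$, the map $g$ takes $\underline\pi_{2,0}(E/p)(F)=K_2(F)/p$ bijectively onto the subgroup $K_2(F)/p$ of $K_2(F;\ZZ/p)$.

It remains to lift $g$ to $ksl^\wedge_p$.
Let $B=KGL/ksl$.
The effective spectrum $E$ is $2$-connective, while the weight zero homotopy sheaves of $B/p^a$ vanish above degree two.
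So the space of maps $E\to B/p^a$ is discrete, and such a map is null if it vanishes on $\underline\pi_{2,0}$.
The map induced by $g$ does vanish there, because $\sum c_l\gamma^l$ takes $K_2(F)$ into the subgroup $K_2(F)/p^a$ of $K_2(F;\ZZ/p^a)$.
Passing to the limit over $a$, we see that $E\to B^\wedge_p$ is null, so $g$ lifts to a map $E\to ksl^\wedge_p$.
By the previous paragraph, the induced map of effective spectra $E/p\to ksl/p$ is an isomorphism on all the sheaves $\underline\pi_{i,0}$.
It is therefore an equivalence.
\end{proof}

By the recognition principle of \cite{EHKSY}, very effective spectra over a perfect field are the same thing as grouplike motivic spaces with framed transfers.
Theorem \ref{AP} thus says that, up to $p$-adic equivalence of the associated spectra, the usual transfers are the only coherent system of framed transfers on $BSL$.

\end{document}
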